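# A smooth isotropic medium for which every wave number is a transmission eigenvalue

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that interior transmission eigenvalues need not be discrete. Every bounded Lipschitz domain in $\mathbb R^d$, $d\ge2$, carries a smooth real refractive index, arbitrarily close to $1$ and different from $1$ almost everywhere in the domain, for which every complex number is a transmission eigenvalue. We also construct smooth radial media whose non-scattering wave numbers are dense in $(0,\infty)$.

## 1. Introduction

Let $D\subset\mathbb R^d$, $d\ge 2$, be a bounded Lipschitz domain with refractive index $1+m$. A number $k\in\mathbb C$ is a *transmission eigenvalue* if there is a nonzero pair $u,v\in L^2(D)$ with
$$\Delta u+k^2(1+m)u=0,\qquad \Delta v+k^2v=0\quad\text{in }D,\qquad u-v\in H^2_0(D).\tag{1}$$
We call $k>0$ *non-scattering* if $v$ can moreover be taken to be a Herglotz wave. In that case $1$ is an eigenvalue of the scattering matrix.

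**Previous results.** Colton, Kirsch and Päivärinta [3] proved discreteness of the real transmission eigenvalues for contrasts $m$ of one sign. Sylvester [13] proved discreteness in $\mathbb C$ assuming only that $m$ has one sign and is bounded away from zero near $\partial D$; see also Kirsch [7]. Contrasts that vanish on $\partial D$ to a fixed finite order, with one sign nearby, were treated by Serov and Sylvester [11], Lakshtanov and Vainberg [8], and Vodev [14].

The 2026 survey of Cakoni and Vogelius [1, §2.2] calls it a long-standing open problem to understand the spectrum without conditions on the contrast. The first question is whether it is still discrete. For anisotropic media, a change of variables fixing the boundary makes every $k$ an eigenvalue (see [2]), but this gives no example for (1). Radial media have been known since Colton and Monk [4] to possess sequences of non-scattering wave numbers tending to infinity. To my knowledge, no real isotropic medium was known for which they have a finite accumulation point.

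**New results.** We answer the discreteness question negatively.

**Theorem 1.** *Let $D\subset\mathbb R^d$, $d\geq2$, be a bounded Lipschitz domain. Let $m_0\in C_c^\infty(D)$ be real, $s\in\mathbb N$ and $\epsilon_0>0$. There is a real $m\in C^\infty(\mathbb R^d)$ with*
$$m=0\text{ outside }D,\qquad m\ne0\text{ a.e. in }D,\qquad \|m-m_0\|_{C^s}<\epsilon_0,$$
*for which every $k\in\mathbb C$ is a transmission eigenvalue. The eigenfunctions $u,v$ can be taken in $C^\infty(\overline D)$, with $u-v$ vanishing to infinite order on $\partial D$.*

Theorem 1 does not assert that $v$ extends across $\partial D$. For actual non-scattering we prove the following.

**Theorem 2.** *Let $d\ge2$ and let $k_1,k_2,\ldots>0$ be any sequence. There is a real radial $m\in C^\infty(\mathbb R^d)$, $m\not\equiv0$, supported in the closed unit ball and arbitrarily small in any given $C^s$ norm, for which every $k_j$ is non-scattering.*

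**Method.** The starting point for Theorem 2 is the idea of Gell-Redman and Hassell [5]. Transparency means matching of Cauchy data, and disjoint wells impose separate matching conditions. For generic parameters these conditions have no common solution, so the medium is never transparent.

For Theorem 2 we tune disjoint radial wells so that the matching Wronskians of [5] do vanish. For Theorem 1 we prove an analogous non-transparency property for the *adjoint of the linearized problem*. We place many disjoint rescaled wells near $\partial D$ and illuminate each by a wave with generic frequencies. The resulting adjoint conditions have no common solution, in a quantitative sense (§§3–5). By duality, the wells can then cancel any small mismatch, for all $k$ at once. A Newton iteration finishes the proof (§6).

Making a linearization surjective by a generic choice of the unknown goes back to Nash [9] and Gromov [6, §2.3.8]. Deriving quantitative Runge approximation from unique continuation is as in Rüland and Salo [10].

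Throughout, $\Delta=\sum\partial_j^2$, the dot product is bilinear, and $\xi^2=\xi\cdot\xi$.

## 2. Proof of Theorem 2

For $l\ge1$ put $\nu=l+(d-2)/2$. Let $y$ solve
$$(ry')'=\big(\nu^2/r-k^2(1+m)r\big)y,\qquad y\sim r^\nu\ \text{ at }0,$$
and let $y_0$ be the solution for $m=0$. The function $g=y/r^\nu$ satisfies
$$g(r)=1-\frac{k^2}{2\nu}\int_0^r\big(1-(t/r)^{2\nu}\big)(1+m(t))\,g(t)\,t\,dt .$$
So $y$ depends smoothly on $m\in C[0,1]$, and $g\to1$ uniformly on $[0,1]$ as $l\to\infty$. Set
$$\mathcal W(l,k;m)=(yy_0'-y'y_0)(1)=k^2\int_0^1m\,y\,y_0\,r\,dr .$$
If $\mathcal W=0$, then $y$ is a nonzero multiple of $y_0$ to the right of $\operatorname{supp}m$. The Herglotz wave $r^{1-d/2}y_0(r)Y_l$, with $Y_l$ a spherical harmonic of degree $l$, then does not scatter.

Start with a small nonzero $m_0\in C_c^\infty(0,1)$. Suppose that $m_j\in C_c^\infty(0,1)$ and $l_1<\dots<l_j$ satisfy $\mathcal W(l_i,k_i;m_j)=0$ for $i\le j$.

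Take an interval $I\Subset(0,1)$ to the right of the supports of $m_0$ and $m_j$. The derivative of the $i$th Wronskian in a direction $\varphi\in C_c^\infty(I)$ is a nonzero multiple of $\int\varphi\,y_{0,i}^2\,r\,dr$. The functions $y_{0,i}^2$ are analytic on $(0,\infty)$ and have different orders at $0$, so they are linearly independent on $I$. Choose $\varphi_1,\dots,\varphi_j\in C_c^\infty(I)$ making the matrix of derivatives invertible.

Let $0\le\chi\in C_c^\infty(0,1)$ be nonzero and supported strictly to the right of $I$. The implicit function theorem gives a continuous curve
$$m^t=m_j+t\chi+\sum_i c_i(t)\varphi_i,\qquad |t|\le t_0,\qquad c_i(0)=0,$$
on which the first $j$ Wronskians vanish. For large $l$ the outer well dominates the integral, so $\mathcal W(l,k_{j+1};m^{\pm t_0})$ has sign $\pm$. Fix such an $l=l_{j+1}>l_j$, and let $m_{j+1}=m^t$ with $t$ a zero of this Wronskian.

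Since $t_0$ may be arbitrarily small, we can make $m_j$ converge in $C^\infty$ to a limit as close to $m_0$ as desired. The limit equals $m_0$ on $\operatorname{supp}m_0$, and all the Wronskians vanish by continuity. ∎

## 3. Generic frequencies

In §§3–4, $N\ge2$ is an integer and constants are independent of $N$. We write $A\preceq B$ for $|A|\le e^{CN}B$.

A polynomial on $\mathbb C^d$ is *tame* if it is bounded by $(2+|\xi|)^{CN}$. Equivalently, it has degree $O(N)$ and coefficients $\preceq1$. A point of a finite set $Y$ is *separated in $Y$* if some tame polynomial $\pi$ equals $1$ there and $0$ on the rest of $Y$. Replacing $\pi$ by $1-(1-\pi^T)^T$, we may require these values to any fixed order $T$.

Let $\mathcal T$ consist of $O(N)$ points on a line, at mutual distances at least $1/(CN)$. By Stirling's formula, for each $z\in\mathbb C$,
$$\prod_{t\in\mathcal T\setminus\{t_z\}}\min(1,|z-t|)\ge e^{-CN},\tag{2}$$
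where $t_z$ is a point of $\mathcal T$ nearest to $z$.

Now let $\mathcal T\subset[1,2]$, and let $p$ be a polynomial of bounded degree with some coefficient of modulus at least $1/C$. On $[1,2]$ we have $|p(t)|\ge C^{-1}\prod_{p(z)=0}\min(1,|t-z|)$. Applying (2) to each root gives, for $\tau\le1$,
$$|p|\ge\tau\text{ on }\mathcal T\quad\Longrightarrow\quad\prod_{t\in\mathcal T}|p(t)|\ge e^{-CN}\tau^C.\tag{3}$$

**Lemma 3.** *There are sets $Z_0,\dots,Z_{N-1}\subset\{a\in\mathbb C^d:a^2=0,\ 1\le|a|\le C\}$, each with between $3$ and $C$ elements, such that the $2N$ sets $Z_j,\overline Z_j$ are disjoint. With $Z=\{0\}\cup\bigcup_j(Z_j\cup\overline Z_j)$, the following hold for all $i,j$.*

**(F1)** *The origin is an affine combination of $Z_j$. Every unit vector is a linear combination of $\overline Z_i\cup Z_j$. In both cases the coefficients are $\preceq1$.*

**(F2)** *For $a\in Z\setminus\{0\}$ there is a polynomial $R_a$ that is a tame multiple of $(\xi+a-c)^2$ for each $c\in Z\setminus\{a\}$. With $\varrho(\xi)=\min(1,\operatorname{dist}(\xi,Z))$,*
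$$|\xi^2|+\sum_{a\in Z_j\cup\overline Z_j}|R_a(\xi)|\ge(2+|\xi|)^{-CN}\varrho(\xi)^C .$$

**(F3)** *Every point of $Z$ is separated in $Z$. If $a\in Z\setminus\{0\}$ and $b\in Z\setminus\{a,\bar a\}$, then $a+b$ is separated in $Z+Z$.*

**(F4)** *For such $a,b$, if $b=0$ or $(a,b)\in\overline Z_i\times Z_j$, then $\{a,b\}$ is the only pair in $Z$ with sum $a+b$. Also, there are distinct $a_j,b_j\in Z_j$ such that every pair with sum $a_i+b_j$ has the form $\{a_{i'},b_{j'}\}$ with $i'+j'=i+j$.*

*Proof for $d=2$.* Put $\zeta=(1,\mathrm i)$ and $Z_j=\{(4+l+\frac j{2N})\zeta:l=0,1,2\}$. Let $a_j,b_j$ correspond to $l=0,1$. Then (F1) and (F4) are immediate.

Write $\xi=\xi_+\zeta+\xi_-\bar\zeta$, so that $\xi^2=4\xi_+\xi_-$. These coordinates of $Z+Z$ lie in a bounded part of $(2N)^{-1}\mathbb Z$. So (F3) follows from (2) and Lagrange interpolation in each coordinate.

Let $\mathcal T=\{t:t\zeta\in Z\}$. For $a=t\zeta\ne0$ put
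$$R_a=\prod_{t'\in\mathcal T\setminus\{t\}}(\xi_++t-t')\prod_{t'\in\mathcal T}(\xi_--t'),$$
and define $R_{\bar a}$ by exchanging $\xi_+$ and $\xi_-$. These have the required factors. By (2), $|R_a|\ge e^{-CN}\varrho$ on the line $\xi_+=0$. By the mean value theorem, such a bound persists when $|\xi_+|\le(2+|\xi|)^{-C'N}\varrho(\xi)$, with $C'$ large. The same holds for $R_{\bar a}$ and $\xi_-$. At all other points $|\xi^2|\ge4(2+|\xi|)^{-2C'N}\varrho^2$. This proves (F2).

*Proof for $d\ge3$.* Let $G=t^2+t^4+\dots+t^{2d-4}$ and
$$\gamma(t)=(1+\mathrm i)\,t\,\big(1-G,\ \mathrm i(1+G),\ 2t,\dots,2t^{d-2}\big),\qquad 1\le t\le2 .$$
Then $\gamma^2=0$. Comparing degrees shows that $1,\gamma_1,\dots,\gamma_d$ are linearly independent, and so are $1,\operatorname{Im}\gamma_1,\dots,\operatorname{Im}\gamma_d,|\gamma|^2$. The linear form $\xi_1-\mathrm i\xi_2$ takes the values
$$2(1+\mathrm i)t\ \text{ on }\gamma,\qquad 2(\mathrm i-1)tG\ \text{ on }\bar\gamma.\tag{4}$$

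Put $\ell=(d+2)(4d+2)+d+1$ and $Z_j=\{\gamma(t_{j,l}):0\le l<\ell\}$, with parameters
$$t_{j,l}\in1+\tfrac l\ell+\tfrac j{2\ell N}+\big[0,\tfrac1{4\ell N}\big].$$
Conjugate points share a parameter. With $\Gamma(a,c)=(1,2(a-c),-2a\cdot c)\in\mathbb C^{d+2}$ we have
$$(\xi+a-c)^2=(\xi^2,\xi,1)\cdot\Gamma(a,c).$$
Consider the following polynomials in the parameters:

- **(a)** determinants with $d+2$ rows $\Gamma(a,c)$, where $a\in\bigcup Z_j$, $c\in Z\setminus\{0,a\}$, and no two rows share a parameter;
- **(b)** determinants with rows $(1,a)$, for $d+1$ distinct points of one $Z_j$;
- **(c)** $(a+b-c)^2$, with $a,b$ as in (F3) and $c\in Z\setminus\{a,b\}$.

None vanishes identically. For (b) this follows from the independence of $1,\gamma_1,\dots,\gamma_d$.

For (a) it suffices that each row spans $\mathbb C^{d+2}$ as its parameters vary. Suppose $(X_2,X_1,X_0)$ annihilates all its values. If $c\ne\bar a$, varying $c$ gives $X_1+X_0a=0$ for all $a$, so $X=0$. If $c=\bar a$, use the independence of $1,\operatorname{Im}\gamma_j,|\gamma|^2$.

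For (c), if $c\ne\bar a$, the expression is a nonconstant affine function of $a$. If $c=\bar a$, it equals $2b\cdot(a-\bar a)-2|a|^2$, which is not identically zero either.

These are at most $N^C$ polynomials of bounded degree with Gaussian integer coefficients. So we can choose the parameters in a grid $N^{-C'}\mathbb Z$, with $C'$ a large integer, at a point where their product is nonzero. Each of them then has modulus at least $N^{-C}$. In particular (b) gives (F1).

To prove (F2), put $R_a=\prod_{c\in Z\setminus\{a\}}(\xi+a-c)^2$ and fix $\xi\notin Z$. The points of $Z_j$ are at mutual distances at least $1/C$. Hence all but at most one satisfy $|\xi+a|\ge1/(2C)$; call these *good*. Put $\tau=N^{-C_1}\varrho(\xi)$, with $C_1$ large.

We claim that, for some good $a$, every factor of $R_a(\xi)$ has modulus at least $\tau$. Otherwise choose for each good $a$ a point $c(a)$ that violates this. If $d+1$ good points had the same $c(a)=c$, then
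$$(\xi+a-c)^2=(\xi-c)^2+2a\cdot(\xi-c)$$
and (b) would give $|\xi-c|\le N^C\tau<\varrho(\xi)$, which is impossible. So each $c$ occurs at most $d$ times.

Discard the pairs $(a,c(a))$ with $c(a)=0$. Each parameter occurs in at most $2d+1$ of the remaining pairs. By the choice of $\ell$, we can select $d+2$ pairs of which no two share a parameter. Then (a) gives $|(\xi^2,\xi,1)|\le N^C\tau<1$, a contradiction. This proves the claim.

For that $a$, the factor $(\xi+a)^2-2c\cdot(\xi+a)$, with $c=\gamma(t)$ or $c=\bar\gamma(t)$, is a polynomial in $t$ to which (3) applies. This proves (F2).

Points of $Z$ are separated by Lagrange interpolation in $\xi_1-\mathrm i\xi_2$, using (2) and (4). For $a,b$ as in (F3), the polynomial $\prod_{c\ne a,b}(\xi-c)^2$ vanishes at every sum involving a point other than $a,b$. Since $|a+b|\ge1$ by (4), its modulus at $a+b$ is at least $e^{-CN}$, by (c) and (3). Multiply it by affine functions that vanish at $2a$ and $2b$, respectively, and equal $1$ at $a+b$. This proves (F3). It also shows that $\{a,b\}$ is the only pair with sum $a+b$, which gives (F4). ∎

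**Lemma 4.** *For each $T$ there is $T'=T'(T,d)$ with the following property. For each $j$, every tame $g$ vanishing to order $T'$ on $Z$ can be written, with tame $g_0,g_a$, as*
$$g=g_0\,(\xi^2)^T+\sum_{a\in Z_j\cup\overline Z_j}g_aR_a^T .$$

*Proof.* We use Skoda's division theorem [12]. Let $f=(f_1,\dots,f_p)$ and $g$ be entire on $\mathbb C^d$, let $\phi$ be plurisubharmonic, and put $q=\min(d,p-1)$. If $I=\int|g|^2|f|^{-4q-2}e^{-\phi}<\infty$, then $g=\sum f_ih_i$ with entire $h_i$ satisfying $\int|h|^2|f|^{-4q}e^{-\phi}\le2I$.

Take for $f$ the polynomials $(\xi^2)^T$ and $R_a^T$, and take $\phi=C'N\log(1+|\xi|^2)$. Taylor's formula gives $|g|\le(2+|\xi|)^{CN}\varrho^{T'}$. By (F2), $I\preceq1$ if $T'$ is large in terms of $T,d$, and $C'$ is large. Since $f$ is tame, the mean value inequality gives $|h|\le(2+|\xi|)^{CN}$. So the $h_i$ are tame polynomials. ∎

## 4. A non-transparent model well

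Let $e_0,\dots,e_{N-1}$ be the standard basis of $\mathbb R^N$. Let $S$ be a weighted shift:
$$Se_j=\sigma_je_{j+1},\quad Se_{N-1}=0,\qquad 0<\sigma\le\sigma_0\le\dots\le\sigma_{N-2}\le\varepsilon\le1 .$$
It will represent multiplication by $k^2$ on truncated power series. For $a\in Z_j\cup\overline Z_j$ put
$$\omega_a=\frac{\bar a}{2|a|^2},\qquad q_a(x)=\exp\big(-(\omega_a\cdot x)S\big)e_j,$$
and define
$$V(x)=\sum_{a\in Z\setminus\{0\}}e^{a\cdot x}q_a(x).$$
Since $a^2=\omega_a^2=0$ and $2a\cdot\omega_a=1$, we have $\Delta V+SV=0$. Also $V$ is real on $\mathbb R^d$, $e_0\cdot V(0)\ge6$, and $|V(x)|\le CNe^{C|x|}$ on $\mathbb C^d$.

The next result says that the single scalar function $(V+P)\cdot\Phi$ controls all $N$ components of an adjoint solution $\Phi$.

**Proposition 5.** *For each integer $\kappa\ge1$ there is $C=C(d,\kappa)$ such that the following holds whenever $\varepsilon^2/\sigma\le e^{-CN}$. Let $x_0\in\mathbb R^d$ with $|x_0|\le dN$, and let $\Delta\Phi+S^{\mathsf t}\Phi=0$ near $x_0$. Let $P$ be an $\mathbb R^N$-valued polynomial of degree at most $\kappa$ whose derivatives of all orders at $x_0$ are bounded by $\Lambda\ge1$. Write $[G]=\max_{|\beta|\le CN}|\partial^\beta G(x_0)|$. Then*
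$$|\Phi(x_0)|\le e^{CN}\sigma^{-1}\Lambda^2\,\mathcal E,\qquad \mathcal E:=[(V+P)\cdot\Phi]+\Lambda\varepsilon^\kappa[\Phi].$$

*Proof.* The argument uses boundedly many tameness constants, depending only on $d,\kappa$. We take $C$ large enough to cover all derivatives that occur. Put $q_0=P$, so that $(V+P)\cdot\Phi=\sum_{c\in Z}e^{c\cdot x}q_c\cdot\Phi$.

**Step 1: isolating one term.** We have
$$\Delta(q\cdot\Phi)=\Delta q\cdot\Phi+2\sum_j\partial_jq\cdot\partial_j\Phi-Sq\cdot\Phi .$$
So each application of $\Delta$ either differentiates $q$ or multiplies it by $S$. Each derivative of $q_c$, $c\neq0$, produces a factor $S$, and $q_0$ has degree at most $\kappa$. Hence the derivatives of order $O(N)$ of $\Delta^{2\kappa}(q_c\cdot\Phi)$ at $x_0$ are $\preceq\Lambda\varepsilon^\kappa[\Phi]$.

Apply $R_a(\partial-a)^{2\kappa}$ to $(V+P)\cdot\Phi$. For each $c\ne a$, this operator contains the factor $((\partial-c)^2)^{2\kappa}=e^{c\cdot x}\Delta^{2\kappa}e^{-c\cdot x}$. Therefore, for tame $g$ and $a\ne0$,
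$$(gR_a^{2\kappa})(\partial)(q_a\cdot\Phi)(x_0)\preceq\mathcal E.\tag{5}$$

**Step 2: $\Phi$ is nearly an exponential sum.** We claim that for $0\le l\le\kappa$ there is $T_l=T_l(d,\kappa)$ such that
$$g(\partial)\Phi(x_0)\preceq\mathcal E+\varepsilon^l[\Phi]\quad\text{for all tame $g$ vanishing to order $T_l$ on $Z$.}\tag{6}$$
This is trivial for $l=0$. Given $T_l$, put $T=T_l+2\kappa$ and $T_{l+1}=T'$. Fix $j$ and decompose $g$ by Lemma 4. Note that $\xi^2$ and $R_a$ vanish on $Z$; at $\xi=a$ this follows from the factor $(\xi+a)^2$.

For $G=g_aR_a^T$, Leibniz' formula reads
$$G(\partial)(q_a\cdot\Phi)=\sum_\beta\frac1{\beta!}\,\partial^\beta q_a\cdot G^{(\beta)}(\partial)\Phi .$$
At $x_0$ the left side is $\preceq\mathcal E$ by (5). The terms with $|\beta|\ge\kappa$ total $\preceq\varepsilon^\kappa[\Phi]$. For $|\beta|<\kappa$, the induction hypothesis applies to $G^{(\beta)}$. Moreover $q_a(x_0)-e_j$ and $\partial^\beta q_a(x_0)$, for $0<|\beta|<\kappa$, are $\preceq\varepsilon$. Thus
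$$e_j\cdot G(\partial)\Phi(x_0)\preceq\mathcal E+\varepsilon^{l+1}[\Phi].$$
The term $g_0(\xi^2)^T$ obeys the same bound, because $\Delta\Phi=-S^{\mathsf t}\Phi$. This proves (6).

Now let $T=T_\kappa$. By (F3), choose tame $\pi_b$, $b\in Z$, equal to $1$ at $b$ and to $0$ on $Z\setminus\{b\}$, to order $T$. Define vector polynomials $p_b$ of degree less than $T$ by
$$\partial^\beta p_b(x_0)=e^{-b\cdot x_0}\,(\partial-b)^\beta\pi_b(\partial)\Phi(x_0),\qquad|\beta|<T .$$
We measure polynomials in $x$ by the norm $\|p\|=\max_\beta|\partial^\beta p(x_0)|$. Then $\|p_b\|\preceq[\Phi]$.

For tame $g$, let $g^b$ be its Taylor polynomial at $b$ of degree less than $T$. Then $g-\sum_b\pi_bg^b$ vanishes to order $T$ on $Z$. So (6) gives
$$g(\partial)\Big(\Phi-\sum_{b\in Z}e^{b\cdot x}p_b\Big)(x_0)\preceq\mathcal E\quad\text{for all tame }g.\tag{7}$$

**Step 3: relations between the amplitudes.** Insert (7) in the equation for $\Phi$ and apply $\pi_b(\partial)$. This gives
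$$\|(\Delta+2b\cdot\nabla+S^{\mathsf t})p_b\|\preceq\mathcal E.\tag{8}$$
Next insert (7) in $(V+P)\cdot\Phi$, and from now on replace each $q_a$ by its Taylor polynomial of degree $\kappa$ at $x_0$. The derivatives of order $O(N)$ of $\sum_{a,b}e^{(a+b)\cdot x}q_a\cdot p_b$ at $x_0$ are then $\preceq\Lambda\mathcal E$. The separating polynomials of (F3), taken to high enough order, extract individual frequencies. By (F4),
$$\|q_a\cdot p_b+q_b\cdot p_a\|\preceq\Lambda\mathcal E\tag{9}$$
if $a\ne0=b$, or if $a\in\overline Z_i$, $b\in Z_j$, $b\ne\bar a$. Also, for every $l$,
$$\Big\|\sum_{i+j=l}(q_{a_i}\cdot p_{b_j}+q_{b_j}\cdot p_{a_i})\Big\|\preceq\Lambda\mathcal E.\tag{10}$$

**Step 4: solving the relations.** Let $X=\max_{b\ne0}\|p_b\|$. In this step $a\in\overline Z_i$ and $b\in Z_j$.

First work modulo errors $\preceq\Lambda\mathcal E+\varepsilon X$. Then (9) says $e_i\cdot p_b\equiv-e_j\cdot p_a$. Since each $Z_j$ has at least three points, both sides are congruent to a polynomial $A_{ij}$ independent of $a$ and $b$. By (8), $(\Delta+2c\cdot\nabla)A_{ij}\equiv0$ for all $c\in\overline Z_i\cup Z_j$. By (F1), first $\Delta A_{ij}\equiv0$ and then $\nabla A_{ij}\equiv0$. So we may take $A$ to be a constant matrix. Together with (10), this gives
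$$p_b\equiv Ae_j,\qquad p_a\equiv-A^{\mathsf t}e_i,\qquad\sum_{i+j=l}A_{ij}\equiv0.\tag{11}$$

Next work modulo errors $\preceq\Lambda\mathcal E+\varepsilon^2X$. Expanding $q_a,q_b$ to first order in $S$, and using (11) in the first-order terms, turns (9) into
$$e_i\cdot p_b+(\omega_b\cdot x)(AS)_{ij}\equiv-e_j\cdot p_a+(\omega_a\cdot x)(S^{\mathsf t}A)_{ij}.$$
Again both sides are congruent to one polynomial $Y_{ij}$. Put $B=S^{\mathsf t}A-AS$. Then (8) and (11) give
$$(\Delta+2b\cdot\nabla)Y_{ij}\equiv-B_{ij},\qquad(\Delta+2a\cdot\nabla)Y_{ij}\equiv B_{ij}.$$
Taking the affine combinations in (F1), we get $-B_{ij}\equiv\Delta Y_{ij}\equiv B_{ij}$. Hence, for $0\le i,j\le N-2$,
$$B_{ij}=\sigma_iA_{i+1,j}-\sigma_jA_{i,j+1}\preceq\Lambda\mathcal E+\varepsilon^2X .$$

Solve this recursion along each antidiagonal, moving outward from a middle entry. The weights are nondecreasing, so every multiplier lies in $(0,1]$. Each entry is therefore a multiple of the middle entry by a number in $(0,1]$, up to an error $\preceq\sigma^{-1}(\Lambda\mathcal E+\varepsilon^2X)$. The last relation in (11) then bounds the middle entry, and the first two bound $X$:
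$$X\preceq\sigma^{-1}(\Lambda\mathcal E+\varepsilon^2X)+\varepsilon X .$$
Since $\varepsilon\le\varepsilon^2/\sigma\le e^{-CN}$, we can absorb $X$ and obtain $X\preceq\sigma^{-1}\Lambda\mathcal E$.

Finally, (9) with $b=0$ gives $\|p_0\|\preceq\Lambda\mathcal E+\Lambda X+\varepsilon\|p_0\|$. So $\|p_0\|\preceq\sigma^{-1}\Lambda^2\mathcal E$, and (7) with $g=1$ finishes the proof. ∎

## 5. A layer of wells

### Parameters and tools

Put
$$D_t=\{x\in D:\operatorname{dist}(x,\partial D)\ge t\},\qquad O_t=\{x:t\le\operatorname{dist}(x,D)\le1\}.$$
The *depth* of $x\in D$ is $\operatorname{dist}(x,\partial D)$. The number $\theta\in(0,\frac14]$ will be fixed in Lemma 7, depending only on $D$. For large $L$ set
$$\delta_L=e^{-L/(\log L)^{1/4}},\qquad N_L=L/(\log L)^{1/2},\qquad L'=(1+\theta)L,$$
$$\delta=4\delta_{L'},\qquad\rho=\sqrt L,\qquad K=D_{\delta_L},\qquad K'=D_{\delta_{L'}} .$$
In this section $2\le N\le2N_L$, and $S$ is a shift on $\mathbb R^N$ with nondecreasing weights in $[1,\rho]$. For each fixed $C\geq1$, as $L\to\infty$,
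$$\delta^{-C}=e^{o(L)},\qquad e^{C\rho}(CL/N)^{CN}=\delta^{-o(1)},\qquad\delta/\delta_L\le\delta^{\theta/2}.\tag{12}$$
Below, exponents $C$ in $\delta^{-C}$ depend only on $D$. The threshold for "$L$ large" may depend on all fixed parameters.

We use four standard facts. They hold for both $S$ and $S^{\mathsf t}$, with constants independent of $N$.

**(T1)** There are real functions $E_l=|x|^{2l+2-d}(c_l+c_l'\log|x|)$ such that $E_0$ is a fundamental solution of $\Delta$ and $\Delta E_l=-E_{l-1}$. The recursion for the coefficients gives, on bounded sets,
$$|\partial^\beta E_l(x)|\le C_\beta^{l+1}(l!)^{-2}|x|^{3/2-d-|\beta|}.$$
So $E(\lambda)=\sum\lambda^lE_l$ is a fundamental solution of $\Delta+\lambda$, entire in $\lambda$. Likewise $E(S)$ is a fundamental solution of $\Delta+S$.

**(T2)** If $\Delta U+SU=0$ on a ball of radius $t\le\rho^{-1/2}$, then $U$ extends holomorphically to the concentric complex ball of radius $c_0t$, with bound $C\sup|U|$. Indeed, $\sum_l y^{2l}S^lU(x)/(2l)!$ is harmonic in $(x,y)$. The usual interior estimates follow in the same way.

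**(T3)** Let $g$ be vector-valued and holomorphic for $|\tau|<R$, where $R\geq6$. Suppose $|g|\le B_1$ there, and $|g|\le B_0\le B_1$ on $[3,R)$. Then
$$|g(\tau)|\le B_0(B_1/B_0)^{C/\sqrt R}\qquad\text{for }|\tau|\le3 .$$
This is the two-constants theorem in a slit disc.

**(T4)** Let $\Delta U+SU=0$ and $|U|\le B_1$ on the $\delta/8$-neighbourhood of a path of length at most $C_1\delta$. Suppose $|U|\le B_0\le B_1$ on the ball of radius $c_1\delta$ about one endpoint. Then at the other endpoint
$$|U|+\delta|\nabla U|\le CB_0^\vartheta B_1^{1-\vartheta},$$
where $C$ and $\vartheta\in(0,1)$ depend only on $d,C_1,c_1$. This follows from (T2) and the two-constants theorem along a chain of balls.

Choose a maximal set of points $x_\alpha$ of depth $\delta$ at mutual distances at least $\delta$. There are $O(\delta^{-d})$ of them. The *wells* are the cubes
$$Q_\alpha=x_\alpha+[-r\delta,r\delta]^d,$$
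where $r>0$ is small and depends only on $D$.

### Prescribing the wave in the wells

**Lemma 6.** *If $r$ is small enough, independently of $\theta$, then the following holds for large $L$. Let $0<\eta<1$, and let $\Delta U_\alpha+SU_\alpha=0$ with $|U_\alpha|\le\delta^{-1}$ on $B(x_\alpha,\delta)$. There is an $\mathbb R^N$-valued measure $\mu$ on $O_\delta$ with $\|\mu\|\le\delta^{-C}\eta^{-1/4}$ and*
$$|E(S)*\mu-U_\alpha|\le\delta^{-C}\eta^4\ \text{ on each }Q_\alpha,\qquad|E(S)*\mu|\le\delta^{-C}e^{-3L}\ \text{ on }K .$$

*Proof.* Take vector measures $\nu_\alpha$ on $Q_\alpha$ and $\nu_0$ on $K$. Let $\psi_\alpha,\psi_0$ be their convolutions with $E(S^{\mathsf t})$, and let $\psi=\psi_0+\sum\psi_\alpha$. Put
$$b=\max_\alpha\ \sup_{\delta/4\le|x-x_\alpha|\le\delta/2}|\psi|,\qquad b_0=\sup_{O_\delta}|\psi| .$$
Let $\chi$ be a cutoff supported in $B(x_\alpha,\delta/2)$ and equal to $1$ on $B(x_\alpha,\delta/4)$. If $\Delta U+SU=0$ on $B(x_\alpha,\delta)$, then $\int U\cdot d\nu_\alpha=\int\psi\cdot[\Delta,\chi]U$. Apply this to $U_\alpha$ and to translates of the fundamental solution. On bounded sets we get
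$$\Big|\int U_\alpha\cdot d\nu_\alpha\Big|\le\delta^{-C}b,\qquad|\psi_\alpha(x)|\le\delta^{-C}b\quad\text{for }|x-x_\alpha|\ge\delta.\tag{13}$$

By the first inequality and the Hahn–Banach theorem in $C(K\cup\bigcup Q_\alpha;\mathbb R^N)$, it suffices to prove
$$b\le\eta^4\sum_\alpha\|\nu_\alpha\|+e^{-3L}\|\nu_0\|+\delta^{-C}\eta^{-1/4}b_0.\tag{14}$$
We may assume $\|\nu_\alpha\|\le\eta^{-4}b$, $\|\nu_0\|\le e^{3L}b$ and $b_0\le b$.

For a real unit vector $\omega$, consider $\tau\mapsto\psi_\alpha(x_\alpha+\delta e^\tau\omega)$. By the formula for $E_l$, it is holomorphic for $|\tau|<R=\frac12\log(1/r)$ and bounded there by $\delta^{-C}\|\nu_\alpha\|$. So (13) and (T3) give
$$|\psi_\alpha(x)|\le\delta^{-C}\eta^{-C/\sqrt R}\,b\qquad\text{for }|x-x_\alpha|\ge\delta/8 .$$

By (13), $|\psi_0|\le\delta^{-C}b$ on $O_\delta$. Let $x$ be within $O(\delta)$ of $\partial D$. Since $D$ is Lipschitz, there is a unit vector $\omega$ with $x+t\omega\in O_\delta$ for $C\delta\le t\le\delta_L$. The function $t\mapsto\psi_0(x+t\omega)$ is holomorphic and bounded by $\delta^{-C}e^{3L}b$ for $|t|<\delta_L/C$. Since $\delta_L/\delta\ge L^2$, (T3) gives $|\psi_0(x)|\le\delta^{-C}b$.

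Each point of the annuli defining $b$ can be joined to the centre of a ball of radius $\delta$ in $O_\delta$ by a path of length $O(\delta)$. Detouring along spheres, we keep the path at distance at least $\delta/4$ from every $x_\alpha$. By (T4), with $\vartheta$ independent of $r$,
$$b\le C\,b_0^\vartheta\big(\delta^{-C}\eta^{-C/\sqrt R}\,b\big)^{1-\vartheta}.$$
Choose $r$ so small that $C/(\vartheta\sqrt R)\le1/4$. Then (14) follows. ∎

### The adjoint estimate

For an integer $s$ define
$$\|G\|_*=\sup\Big\{\Big|\int WG\Big|:\ W\in C_c^\infty\Big(\bigcup_\alpha\operatorname{int}Q_\alpha;\mathbb R\Big),\ \|W\|_{C^s}\le1\Big\}.$$

**Lemma 7.** *There are $\theta$ and $s_*$, depending only on $D$, such that the following holds for fixed $s\ge s_*$, fixed $M_0$, and large $L$. Let $\Delta v+Sv=0$ and $|v|\le\delta^{-d}$ on the $\delta_L/2$-neighbourhood of $D$. Then there is an $\mathbb R^N$-valued measure $\tilde\mu$ on $O_\delta$ such that $h=E(S)*\tilde\mu$ satisfies*
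$$\|\tilde\mu\|\le\delta^{s/2},\qquad|h|\le e^{-2L}\text{ on }K,\qquad e_0\cdot h(x_\alpha)\ge\delta^s.\tag{15}$$
*Moreover, for every smooth real $m$ supported in $K$ with $|m|\le M_0$, and all $\Phi\in C^\infty(\mathbb R^d;\mathbb R^N)$,*
$$\|\Phi\|_{L^2(K)}\le e^{L/5}\Big(\|(\Delta+(1+m)S^{\mathsf t})\Phi\|_{L^2(K')}+\|(v+h)\cdot\Phi\|_*\Big)+e^{-2\theta L}\|\Phi\|_{L^2(K')}.\tag{16}$$

*Proof.* **Construction.** Put $\eta=\delta^s$. Near $x_\alpha$ use the variable $y=N(x-x_\alpha)/(r\delta)$. Then $Q_\alpha$ becomes $[-N,N]^d$, and $S$ becomes $\sigma S$ with $\sigma=(r\delta/N)^2$. With $\varepsilon=\rho\sigma$ we have $\varepsilon\le\varepsilon^2/\sigma\le\delta$. So, by (12), the hypothesis of Proposition 5 holds for any fixed $\kappa$ and large $L$.

Let $V_\alpha(x)=V(y)$ be the corresponding model wave. It is bounded by $\delta^{-1}$ on the complex ball of radius $\delta$ about $x_\alpha$. Apply Lemma 6 with $U_\alpha=V_\alpha$, and put $\tilde\mu=\eta\mu$. This gives (15) if $s_*$ is large.

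Let $P$ be the Taylor polynomial of $v/\eta$ at $x_\alpha$ of degree $\kappa$. By (T2) and $\delta/\delta_L\le\delta^{\theta/2}$, we can fix $\kappa=\kappa(s,\theta,d)$ so that $|P-v/\eta|\le\eta^4$ on $Q_\alpha$ and $\varepsilon^\kappa\le\eta^5$. The $y$-derivatives of $P$ on $Q_\alpha$ are bounded by $\Lambda=\eta^{-1}\delta^{-d-1}$, and
$$|\eta^{-1}(v+h)-(V_\alpha+P)|\le\delta^{-C}\eta^4\quad\text{on }Q_\alpha.\tag{17}$$

**Estimate in one well.** Let $\Psi$ be real, with $\Delta\Psi+S^{\mathsf t}\Psi=0$ and $|\Psi|\le1$ on $B(x_\alpha,\delta/2)$. Put $F=(V_\alpha+P)\cdot\Psi$. Both $F$ and $\Psi$ are holomorphic and bounded by $e^{o(L)}$ on the complex ball of radius $c_0\delta/2$. Since $r$ is small, their Taylor polynomials of degree $J=\lceil L\rceil$ approximate them within $e^{-L}$ on the complex ball of radius $2dr\delta$.

For a polynomial of degree at most $J$ on $[-N,N]$, V. Markov's inequality gives
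$$\sup|p^{(j)}|\le\frac{J^{2j}}{j!\,N^j}\sup|p|\le e^N(J/N)^{2j}\sup|p| .$$
Use this in each variable for the Taylor polynomials, and use Cauchy's estimates for the remainders. By (12), at every point of $Q_\alpha$ and with derivatives taken in $y$,
$$[G]\le\delta^{-o(1)}\big(\sup_{Q_\alpha}|G|+e^{-L}\big),\qquad G=F,\Psi.\tag{18}$$

By Markov's inequality again, the Taylor polynomial of $F$ has one sign and at least half its maximum modulus on a subcube of $Q_\alpha$ of side $r\delta/(CJ^2)$. Test against a bump $W\ge0$ in that subcube with $\int W=1$ and $\|W\|_{C^s}=e^{o(L)}$. With (17) this gives
$$\sup_{Q_\alpha}|F|\le e^{o(L)}\|(v+h)\cdot\Psi\|_*+\delta^{-C}\eta^4\sup_{Q_\alpha}|\Psi|+3e^{-L},$$
where only test functions in $Q_\alpha$ are used.

Insert this and (18) into Proposition 5. The resulting coefficient of $\sup_{Q_\alpha}|\Psi|$ on the right is at most $\delta^{-C}\eta^2$, which is less than $1/2$ if $s_*$ is large. Removing the normalization of $\Psi$, we obtain
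$$\sup_{Q_\alpha}|\Psi|\le e^{o(L)}\Big(\|(v+h)\cdot\Psi\|_*+e^{-L}\sup_{B(x_\alpha,\delta/2)}|\Psi|\Big).\tag{19}$$

**From the wells to $K$.** Write $\mathcal L=\Delta+(1+m)S^{\mathsf t}$. Let $A$ be the expression in large parentheses in (16), and let $B=\|\Phi\|_{L^2(K')}$. We may assume $A\le e^{-L/5}B$, since otherwise (16) is trivial. Put
$$\Psi=\Phi-E(S^{\mathsf t})*(1_{K'}\mathcal L\Phi).$$
By (T1), $\|\Phi-\Psi\|_{H^1(D)}\le e^{o(L)}A$. Also $\Delta\Psi+S^{\mathsf t}\Psi=0$ at depths strictly between $\delta/4$ and $\delta_L$. Hence $|\Psi|\le e^{o(L)}B$ at depths between $\delta/3$ and $3\delta$. By (19), $|\Psi|\le e^{o(L)-L/5}B$ on every well.

By maximality of $\{x_\alpha\}$, every point of depth between $\delta$ and $2\delta$ is joined to some $x_\alpha$ by a path of length at most $2\delta$, with depths in $[\delta/2,2\delta]$. At all such points (T4) gives
$$|\Psi|+|\nabla\Psi|\le e^{o(L)-\vartheta L/5}B,$$
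with $\vartheta$ depending only on $d$ and $r$.

For $U\in C_c^\infty(D)$, Plancherel's theorem and Poincaré's inequality give
$$\|e^{\tau x_1}\Delta U\|_{L^2}\ge2\tau\|\partial_1(e^{\tau x_1}U)\|_{L^2}\ge C^{-1}\tau\|e^{\tau x_1}U\|_{L^2}.$$
Taking $\tau$ to be a large multiple of $\rho$ yields $\|U\|_{L^2}\le e^{o(L)}\|\mathcal LU\|_{L^2}$.

Apply this to $U=\chi\Phi$, where $\chi$ is supported in $D_\delta$, equals $1$ on $D_{2\delta}$, and has $\|\chi\|_{C^2}\le C\delta^{-2}$. We get
$$\|\Phi\|_{L^2(K)}\le e^{o(L)}\big(A+\|[\Delta,\chi]\Phi\|_{L^2}\big)\le e^{o(L)-\vartheta L/5}B .$$
This proves (16) with $\theta=\vartheta/20$. ∎

## 6. The iteration

Write $\lambda=k^2$ and $u=v+\lambda w$. It suffices to solve
$$(\Delta+\lambda)v=0\ \text{ in }D,\qquad(\Delta+\lambda(1+m))w+mv=0\ \text{ in }\mathbb R^d,\qquad\operatorname{supp}w\subset\overline D,\tag{20}$$
with $v\ne0$. We regard $v$ and $w$ as power series in $\lambda$ with real coefficients. Unless stated otherwise, series are measured by the $\ell^2$ norm of their coefficients.

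An *approximate solution of level $L$* is a triple $(m,w,\mu)$ with these properties:

- $m$ is real, smooth, independent of $\lambda$, and supported in $D_{\delta_L}$.
- $w$ is a polynomial in $\lambda$ of degree at most $N_L$, whose coefficients are $H^2(\mathbb R^d)$ functions supported in $D_{\delta_L}$.
- $\mu$ is a polynomial in $\lambda$ of degree at most $N_L$, whose coefficients are measures on $O_{\delta_L}$.
- With $v=E(\lambda)*\mu$, the error $f=(\Delta+\lambda(1+m))w+mv$ satisfies $\|f\|_{L^2}\le e^{-L}$.

**Proposition 8.** *Fix $M_0$ and $s\ge s_*$, and let $L\geq L(s,M_0,D)$. Given an approximate solution of level $L$ with $|m|\le M_0$ and $\|\mu\|\le1$, there is an approximate solution $(m',w',\mu')$ of level $L'$ such that:*

1. *$\|m'-m\|_{C^s}+\|w'-w\|_{L^2}\le e^{-L/2}$ and $\|\mu'-\mu\|\le\delta^{s/2}$.*
2. *$m'=m$ on $K$, and $m'\ne0$ a.e. on $K'\setminus K$.*
3. *$|v'-v|\le e^{-L}$ on $K$. If $\mu=0$, then the constant coefficient of $v'$ is at least $e^{-L/2}$ at some point of $K'$.*

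*Proof.* **Truncation.** Put
$$M=\lceil6L/\log L\rceil,\qquad N_0=\lfloor N_L\rfloor+M,\qquad N=N_0+M.$$
For large $L$ we have $\rho^{-M}\le e^{-3L}$ and $N\le N_{L'}\le2N_L$.

Let $\mathcal H$ be the Hilbert space of real series with orthonormal basis
$$e_j=\rho^{-\max(j-N_0,0)}\lambda^j,\qquad j\geq 0 .$$
Its norm dominates the $\ell^2$ norm, and multiplication by $\lambda$ has norm $\rho$ on it. Let $\Pi$ be truncation modulo $\lambda^N$, and identify its range with $\mathbb R^N$ through $e_0,\dots,e_{N-1}$. Then $\Pi\lambda=S\Pi$, where $S$ is a shift as in §5, and
$$|(1-\Pi)X|_{\ell^2}\le e^{-3L}|X|_{\mathcal H}.\tag{21}$$

By (T1), $|v|_{\mathcal H}\le\delta^{-d}$ on the $\delta_L/2$-neighbourhood of $D$. The terms of $v$ of degree greater than $N_0$ come only from $\lambda^lE_l*\mu$ with $l>M$. Their weights are at most $\rho^{l-M}$, so their total $\mathcal H$ norm on $D$ is at most $\rho^{-M}\delta^{-d}$. The terms of $f$ involving $w$ have degree at most $N_0$. Therefore
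$$\|f\|_{L^2(\mathcal H)}\le2e^{-L}.$$

**Correction.** Apply Lemma 7 to $\Pi v$. Regard $\tilde\mu$ as a polynomial in $\lambda$, and put
$$\mu'=\mu+\tilde\mu,\qquad H=E(\lambda)*\tilde\mu,\qquad v'=v+H.$$
Then $\Pi H=h$, and $|H|_{\mathcal H}\le\delta^{-d}$ on $D$. By (15) and (21), $|H|_{\ell^2}\le2e^{-2L}$ on $K$, and assertion 3 holds.

Put $c_1=2e^{-4L/5}$ and $c_2=2e^{-(1+2\theta)L}$. Consider the convex set of $\mathbb R^N$-valued distributions on $\mathbb R^d$ of the form
$$(\Delta+(1+m)S)z+W\,\Pi v'+g,$$
where $z,g\in L^2(K';\mathbb R^N)$, $W$ is real, smooth and compactly supported inside the wells, and
$$\|z\|_{L^2}\le c_1,\qquad\|W\|_{C^s}\le c_1,\qquad\|g\|_{L^2}\le c_2 .$$
Its support function at $\Phi$ is $2e^{-L}$ times the right side of (16). Since $f$ is supported in $K$, (16) and the Hahn–Banach theorem show that $-\Pi f$ lies in the closure of this set.

Use weak compactness for $z$ and $g$, and the Arzelà–Ascoli theorem for $W$. Then replace the limiting $W$ by a uniformly close smooth admissible one. We obtain $z$ and $W$ as above with
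$$\big\|\Pi\big(f+(\Delta+\lambda(1+m))z+Wv'\big)\big\|_{L^2(\mathcal H)}\le2c_2.\tag{22}$$
In particular $\Delta z\in L^2(\mathbb R^d)$, so $z\in H^2(\mathbb R^d)$.

**The new error.** Put $m'=m+W$ and $w'=w+z$. Since $Ww=0$,
$$f'=\big(f+(\Delta+\lambda(1+m))z+Wv'\big)+mH+\lambda Wz .$$
The first term is controlled by (22) and (21); note that $(1-\Pi)\Delta z=0$. Since $\theta\le1/4$, for large $L$ we get
$$\|f'\|_{L^2}\le2c_2+e^{-3L+o(L)}+Ce^{-2L}+c_1^2<e^{-L'} .$$

Finally, add $t\chi$ to $m'$, where $\chi\ge0$ is smooth and positive exactly at the points of depth strictly between $\delta_{L'}$ and $\delta_L$. For small $t$ all the estimates persist. The zero sets of $W+t\chi$ in this collar are disjoint for different $t$, so for all but countably many $t$ they have measure zero. Level sets of the depth also have measure zero. This gives assertions 1 and 2. ∎

### Proof of Theorem 1

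Let $M_0=\sup|m_0|+1$ and $L_j=(1+\theta)^jL_0$, with $L_0$ large. Perturb $m_0$ slightly, as in the last paragraph, so that it is supported in $D_{\delta_{L_0}}$ and is nonzero a.e. there. Together with $w=0$ and $\mu=0$, this is an approximate solution of level $L_0$.

Apply Proposition 8 repeatedly, with exponents $s_j\ge\max(s,s_*)$ tending to infinity slowly enough that $L_j\ge L(s_j,M_0,D)$. For large $L_0$, assertion 1 preserves the bounds $|m_j|\le M_0$ and $\|\mu_j\|\le1$. The $m_j$ converge in $C^\infty(\mathbb R^d)$ to a real $m$ that vanishes outside $D$ and is within $\epsilon_0$ of the given $m_0$ in $C^s$. By assertion 2, $m\ne0$ a.e. in $D$.

For fixed $R\ge1$, a polynomial $X$ of degree at most $N_{L'}$ satisfies
$$\sup_{|\lambda|\le R}|X(\lambda)|\le(2R)^{N_{L'}}|X|_{\ell^2}=\delta^{-o(1)}|X|_{\ell^2}.$$
So $w_j(\lambda)$ converges in $L^2(\mathbb R^d)$, locally uniformly for $\lambda\in\mathbb C$. By (T1), with $\delta=4\delta_{L_{j+1}}$,
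$$\sup_{|\lambda|\le R}\ \sup_D|\partial^\beta(v_{j+1}-v_j)|\le C_{R,\beta}\,\delta^{s_j/2-d-|\beta|-o(1)} .$$
Since $s_j\to\infty$, the functions $v_j(\lambda)$ converge in $C^\infty(\overline D)$, again locally uniformly in $\lambda$. The limits $v$ and $w$ are entire in $\lambda$. Also $m_jv_j\to mv$ in $C^\infty(\mathbb R^d)$, after extension by zero.

For $|\lambda|<1$ we have $f_j(\lambda)\to0$ in $L^2$, so (20) holds there. By analyticity it holds for every $\lambda\in\mathbb C$. By assertion 3, at some point of $D$ the constant coefficient of $v$ is at least $e^{-L_0/2}-\sum_{j\ge1}e^{-L_j}>0$. So $(v,w)$ is not identically zero.

Given $k\in\mathbb C$, let $(\tilde v,\tilde w)$ be the first nonzero Taylor coefficient of $(v,w)$ at $\lambda=k^2$. It solves (20) with $\lambda=k^2$. Since $m\tilde v\in C^\infty(\mathbb R^d)$, elliptic regularity gives $\tilde w\in C^\infty(\mathbb R^d)$. As $\tilde w$ vanishes outside $\overline D$, it vanishes to infinite order on $\partial D$ and belongs to $H_0^2(D)$.

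If $\tilde v$ were zero, then $\tilde w$ would be a compactly supported solution of $(\Delta+k^2(1+m))\tilde w=0$, and hence zero by unique continuation. So $\tilde v\ne0$, and $(\tilde v+k^2\tilde w,\ \tilde v)$ is a smooth nonzero solution of (1). ∎
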